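# Exact Approximation Thresholds for Facility Location and $k$-Median in $\ell_p$ for $p$ Near 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** The approximability of $k$-Median and Uncapacitated Facility Location (UFL) is now settled in general metrics, and both problems are strictly easier in Euclidean space. To our knowledge, no exact threshold is known in any $\ell_p$ with $1<p<\infty$ and unbounded dimension. We determine the thresholds for an interval of such norms. There is $p_0>1$ such that, for every $p\in(1,p_0]$, the optimal ratio for $k$-Median in $\ell_p$ is $1+(3^{1/p}-1)/e$, and the optimal bifactor for UFL is $(\gamma,\,1+(3^{1/p}-1)e^{-\gamma})$ for every $\gamma\ge1$. Optimality assumes only $\mathbf{NP}\not\subseteq\mathbf{BPP}$. We also beat the general-metric thresholds in every uniformly convex space, and so in every $\ell_p$ with $1<p<\infty$.

## 1 Introduction

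An instance of UFL consists of clients $\mathcal C$ and candidate facilities $\mathcal F$ in a metric space, with opening costs $f_i$. One chooses $S\subseteq\mathcal F$ to minimize $\sum_{i\in S}f_i+\sum_{j\in\mathcal C}d(j,S)$. A *$(\lambda_f,\lambda_c)$-approximation* pays at most $\lambda_fF^*+\lambda_cC^*$ whenever some solution has opening cost $F^*$ and connection cost $C^*$. In $k$-Median, the constraint $|S|\le k$ replaces the opening costs.

In general metrics it is NP-hard to beat $(\gamma,1+2e^{-\gamma})$ for UFL or $1+2/e$ for $k$-Median [GK99, JMS02]. Byrka and Aardal [BA10] matched the first bound for $\gamma\ge1.6774$. OpenAI [OAI26] recently matched the second, which also gives the optimal ratio $1.463$ for UFL; see Hajiaghayi, Mahdian and Mirrokni [HMM26].

Lee and Shin [LS25] showed that Euclidean geometry lowers the bifactor curve slightly for $\gamma\ge1.6774$. Anand et al. [ACC+26] obtained a separation for Euclidean $k$-Means. Byrka et al. [BGH+26b] obtained the Euclidean ratios $1.71955$ for $k$-Median and $1.4561$ for UFL. On the other side, Cohen-Addad, Karthik and Lee [CKL22] derived hardness $1+(3^{1/p}-1)/e$ for $k$-Median in $\ell_1$ and $\ell_2$ from their Johnson Coverage Hypothesis.

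These results leave open how much geometry really helps. Our main theorem gives the exact answer for a range of norms. Throughout, the dimension is part of the input, and algorithms are randomized and run in polynomial time.

**Theorem 1.1.** *There is $p_0>1$ such that the following holds for all $p\in(1,p_0]$, $\gamma\ge1$ and $\varepsilon>0$, with $\sigma=3^{1/p}-1$. In $\ell_p$, $k$-Median has a $(1+\sigma/e+\varepsilon)$-approximation, and UFL has a $(\gamma,\,1+\sigma e^{-\gamma}+\varepsilon)$-approximation.*

To make optimality independent of the Johnson Coverage Hypothesis, we include a direct proof of the lower bounds.

**Theorem 1.2.** *Let $1\le p<\infty$, $\gamma\ge1$, $\varepsilon>0$ and $\sigma=3^{1/p}-1$. Unless $\mathbf{NP}\subseteq\mathbf{BPP}$, in $\ell_p$ there is no $(1+\sigma/e-\varepsilon)$-approximation for $k$-Median and no $(\gamma,1+\sigma e^{-\gamma}-\varepsilon)$-approximation for UFL.*

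In particular, for $p\in(1,p_0]$ the threshold of UFL is the root of $\gamma=1+(3^{1/p}-1)e^{-\gamma}$.

Our method also gives a separation under a weak geometric assumption. For $c\in(0,1]$, call a metric *$c$-thin* if $\mathbb E\,d(X,X')\le(2-c)r$ whenever $X,X'$ are i.i.d. and supported in a ball of radius $r$.

**Theorem 1.3.** *In $c$-thin metrics, the guarantees of Theorem 1.1 hold with $\sigma=2-\Omega(c)$.*

Every uniformly convex space is thin: among any three points of its unit ball, two are at distance bounded away from $2$. For $\ell_p$ we may take $c=2-2^{\max(1/p,\,1-1/p)}$. This follows coordinatewise by interpolation, since $X\mapsto X-X'$ has norm at most $2,\sqrt2,2$ on $L_1,L_2,L_\infty$.

Our $p_0$ is close to $1$, and we do not optimize it. The Euclidean thresholds remain open, and at $p=2$ the constants of [BGH+26b] are better than those of Theorem 1.3.

## 2 High-level Plan

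We round the standard LP, in which $\sum_i x_{ij}=1$ and $0\le x_{ij}\le y_i\le 1$. We assume exact real arithmetic. Split the facilities into co-located *pieces* of mass $y_i\le g$, for a small constant $g$, so that each client uses whole pieces.

**The rounding framework.** We use the iterative rounding of [BGH+26a], with the potential and tapered lists of [OAI26], in the form presented in [HMM26].

A state consists of the remaining pieces $U$, the open facilities $O$, and for each client a set $S_j\subseteq U$ and a weight $w_j\ge1$. Initially $S_j$ is the unit of mass that serves $j$. Put
$$m_j=y(S_j),\qquad V_j=\sum_{i\in S_j}y_id(i,j),\qquad b_j=d(j,O),$$
with the convention $0\cdot\infty=0$. For $z,m\in[0,1]$ define
$$A(z)=1+2\int_0^1(1-e^{-zt})\,dt,\qquad B=A'(z),\qquad P=B/2,\qquad a=a(z,m)=A(z)+B(m-z).$$
The function $A$ is concave, $0.528<B\le1$, and $(1+z)A+zA'=1+3z$.

Fix $\sigma\in[1.99,2]$ and let $\hat a=1+\frac\sigma2(a(z,m_j)-1)$ and $\hat B=\sigma B/2$. The potential is
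$$\phi_j=(\hat a+g)V_j+(1-m_j)b_j,\qquad \Phi=\min_z\sum_jw_j\phi_j .$$
By concavity, the minimum is attained at the mean of the $m_j$ under the weights $w_jV_j$. Each iteration uses this $z$.

While $y(U)\ge1$, each piece $i$ gets a *list* $(q_{hi})_{h\in U}$ with $\sum_hy_hq_{hi}=1$. Let $r_i$ be the least radius of a ball around $i$ containing mass at least $1$. If $r_i=0$, take any list with values in $[0,1]$ supported at the location of $i$. Otherwise choose a *score* $\ell_i(h)$ and set
$$q_{hi}=\min\{1,\ (1-\ell_i(h)/Q_i)_+/P'\},\qquad P'=(1+\eta)P.$$
Here $Q_i$ normalizes the list, and $\eta\le0.01$ is the constant of Lemma 3.2. Thus
$$q_{hi}>0\ \Rightarrow\ \ell_i(h)\le Q_i(1-P'q_{hi}),\qquad q_{hi}<1\ \Rightarrow\ \ell_i(h)\ge Q_i(1-P'q_{hi}).\tag{1}$$

Given integers $n_h\ge1$, an iteration does the following.

1. Choose $h\in U$ with probability proportional to $n_hy_h$ and open its facility.
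2. Remove from $U$, and from every $S_j$, a random set $T$ with $\Pr[i\in T]=q_{hi}/n_h$ and nonpositive pairwise correlations.
3. If $h$ was in $S_j$, also discard from $S_j$ every $i$ with $\hat a\,d(i,j)\ge\min(b_j,d(h,j))$.

When $y(U)<1$, we open at most one more piece, choosing $i$ with probability $y_i$. Client $j$ then pays at most $V_j+(1-m_j)b_j\le\phi_j$ in expectation.

The *drift* of $j$ is $\sum_hn_hy_h\,\mathbb E[\text{change of }\phi_j\mid h]$, with $z$ held fixed. If $V_j>0$, measure distances in units of $c_j=V_j/m_j$, and let $i,t$ be independent samples from $S_j$ according to $y$. Write $m=m_j$, $D_i=d(i,j)$ and $\rho_i=\mathbb E_tq_{ti}$, so that $\mathbb ED_i=1$.

Let $H_i$ and $s_i$ be the averages of $d(h,j)$ and $q_{hi}$ over $h\notin S_j$ under the weights $y_hq_{hi}$. These weights sum to $1-m\rho_i$; if they vanish, put $H_i=s_i=0$. Define
$$\Lambda_i=\rho_i(aD_i+Bm)+P(1-m\rho_i)s_i(1+D_i)-\mathbb E_t(1-q_{ti})(D_t-aD_i)_+,$$
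$$\mathcal E_j=\mathbb E_i[(1-\rho_i)H_i+\Lambda_i].$$
The next lemma adapts the one-client calculation of [OAI26, HMM26].

**Lemma 2.1.** *If $V_j=0$, the drift of $j$ is nonpositive. Otherwise it is at most*
$$V_j\big[C_z(m-z)-\hat B(m-z)^2+m(\mathcal E_j-1-\sigma)\big],$$
*where $C_z$ does not depend on $j$.*

*Proof.* Drop the index $j$, write $d_i$ for the unnormalized distance from $j$ to $i$, and let $b'=\min(b,d_h)$. The term $gV$ has drift at most $-gV$. Let $\phi$ denote the rest of the potential.

If $h\in S$, the new value of $\phi$ is at most $b'-\sum_{i\in S\setminus T}y_i(b'-\hat ad_i)_+$. For $T=\emptyset$ this is at most $\phi$. Hence $n_h$ times the expected change is at most
$$b'-\sum_{i\in S}y_i(1-q_{hi})(b'-\hat ad_i)_+-\phi .$$
This expression is nondecreasing in $b'$, so we may replace $b'$ by $d_h$.

If $h\notin S$, let $m_T$ and $V_T$ be the mass and cost removed from $S$. The change is at most $m_Tb'-\hat aV_T-\hat Bm_TV+\hat Bm_TV_T$. By $2qq'\le q^2+q'^2$,
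$$n_h\mathbb E[m_TV_T]\le\tfrac12\sum_{i\in S}y_iq_{hi}^2(V+md_i)+g\sum_{i\in S}y_iq_{hi}d_i .$$
Summed over $h$, the last term is paid for by $-gV$. Also,
$$\sum_{h\notin S}y_hq_{hi}b'\le(1-m)b+m(1-\rho_i)H_ic_j .$$
If $V=0$, the last summand can be omitted, because either $r_i=0$ or $q_{ti}=1$ for all $t\in S$. (Our scores vanish at the location of $i$.)

Add these bounds. The terms in $b$ cancel, which settles the case $V=0$. For $V>0$, using $\hat a\le a$ and $\hat B\le B$ inside the expectation, we get
$$V[1-(1+m)\hat a-\hat Bm+m\mathcal E_j].$$
Finally, $1+(1+\sigma)m-(1+m)\hat a-\hat Bm$ is a quadratic in $m$ with leading coefficient $-\hat B$, and it vanishes at $m=z$. ∎

Call the lists *$\sigma$-good* if
$$\sum_{j:V_j>0}w_jm_jV_j\big(\mathcal E_j-1-\sigma-0.995B(m_j-z)^2\big)\le0 .$$
By Lemma 2.1 and the choice of $z$, good lists make the weighted sum of the drifts nonpositive.

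**Using the geometry.** In a general metric, a client that loses a piece may be rerouted along three hops of total length $3$. In the Boolean cube with the $\ell_p$ norm, three hops lead to distance at most $3^{1/p}$. We need this value on average in every instance, although individual paths may be straight.

We therefore tilt the list of each piece towards its clients. A positive semidefinite kernel makes the directional terms cancel in the sum over clients. The errors that remain vanish for a client that looks like those in the hard instance, and are otherwise proportional to its *defect*. Section 3 shows that the metric analysis has slack linear in this defect. For $p$ near $1$, the slack absorbs all errors.

## 3 A Comparison Inequality with Slack

A *profile* is a finite probability space with numbers $D_i,R_i\ge0$ and $s_i,q_{ti}\in[0,1]$, where $\mathbb ED_i=1$. Define $\rho_i$ and $\Lambda_i$ as above, and let
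$$G_i=\mathbf 1[D_i\le2]\,(D_i+1-R_i)_+ .$$
The following lemma is a stability version of the comparison inequality of [OAI26]. As there, pieces close to the client pay for the others.

**Lemma 3.1.** *There is $c_0>0$ with the following property. Suppose $R_i(1-Pq_{ti})\le D_i+D_t$ whenever $q_{ti}<1$, and let*
$$W_i=(1-\rho_i)\big(D_i+(1-Ps_i)R_i\big)+\Lambda_i-2D_i-1 .$$
*Then $\mathbb EW_i\le0.995B(m-z)^2-c_0\,\mathbb E[\rho_i+|D_i-1|+G_i]$.*

*Proof.* We drop the index $i$ and write $q$ for $q_{ti}$. Put $\alpha=a-1$ and $L_s=\alpha D+Bm-Psm(1+D)\ge0$. Then
$$W=(1-Ps)\big[(1-\rho)R-D-1\big]+\rho L_s-\mathbb E_t(1-q)(D_t-aD)_+ .\tag{2}$$
Let $c=10^{-4}$ and $\theta=1/a(z,1)$. Obtain $W^*\ge W+c\rho$ by adding $c\rho$ and replacing $aD$ by $D/\theta$ in the last term. This quantity is affine and nondecreasing in $m$. It is also affine in $s$, so it suffices to bound it for $s\in\{0,1\}$.

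In Steps 1–3, assume $m\ge z$. Then $Bm\le\alpha\le m$, so with $\beta=Bm+2c$ we have $L_s+c\le(1-Ps)(\alpha D+\beta)$. Let
$$\tau(q)=\frac{q(1-P)}{1-Pq},\qquad\text{and fix any}\quad\iota\ge\frac{(\max(\alpha,\beta)-1+P)_+^2}{4P(1-P)} .$$
Since $\tau(q)\ge(1-P)q(1+Pq)$, we have $q\max(\alpha,\beta)-\tau(q)\le\iota$. The hypothesis gives
$$(1-q)R\le(1-\tau(q))(D+D_t).\tag{3}$$

*Step 1: all indices.* We claim that
$$W^*\le\iota(D+1)+\mathbb E_t\,\mathbf 1[q=1]\big(\beta-(1-\alpha)D-\iota(D+1)-D_t\big)_+ .\tag{4}$$
It suffices to bound $X=(1-\rho)R-D-1+\rho(\alpha D+\beta)$. Let $\pi=\Pr_t[q=1]$; the case $\pi=1$ is immediate. Let $\bar q$ and $\bar D$ be the means of $q$ and $D_t$ given $q<1$, and put $D'=\max(\bar D,1)$. Averaging the hypothesis gives $R(1-P\bar q)\le D+D'$. Hence
$$X\le(1-\pi)\iota(D+1)+\pi\big(\beta-(1-\alpha)D\big)+(1-\pi)D'-1 .$$
If $D'=\bar D$, then (4) follows from $\mathbb ED_t=1$. If $D'=1$, it follows from $\beta-1\le\iota$.

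*Step 2: indices with $D<\theta$.* Let
$$\kappa=\min_q\,(\tau(q)+1-q)=\frac{2\sqrt{1-P}}{1+\sqrt{1-P}},\qquad S=\min(\kappa-\beta,\ 1-P-\beta/2).$$
For $s=0$, put $\lambda(q)=(\kappa-\tau(q))_+$ and $\kappa_0=\kappa$. For $s=1$, put $\lambda(q)=(1-P)(1-\tau(q))$ and $\kappa_1=1-P$. In both cases $0\le\lambda\le1-q$ and $(1-Ps)\tau+\lambda\ge\kappa_s$. So (3) gives
$$W^*\le\omega(D):=\max_q\big[q(L_s+c)-(1-Ps)\tau(q)D+\lambda(q)D/\theta\big]-\kappa_s .$$
The function $\omega$ is convex. Substitution gives $\omega(0)\le-S$ and $\omega(\theta)\le\iota(\theta+1)+(-S)_+$.

*Step 3: summing.* Let $\nu=\Pr[D<\theta]$ and $\chi=\beta-(1-\alpha)\theta-\iota(\theta+1)$. By (4), the indices with $D\ge\theta$ together charge at most $(1-\nu)(\chi-D_t)_+$ to each $t$.

On $[0,\theta]$, the function $\omega(D)-\iota(D+1)+(1-\nu)(\chi-D)_+$ is convex, so it is largest at an endpoint. It follows that
$$\mathbb EW^*\le2\iota+\max_{0\le\nu\le1}F(\nu),\qquad F(\nu)=\nu(1-\nu)\chi_+-\nu S+(1-\nu)^2(\chi-\theta)_+ .\tag{5}$$
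Indeed, the endpoint $0$ gives at most $F(\nu)$. The endpoint $\theta$ gives at most $\nu(-S)_++(1-\nu)(\chi-\theta)_+\le\max(F(0),F(1))$.

Write $v=1-z$. The Appendix verifies two scalar facts.

* At $m=z+0.45v$, the choice $\iota=0$ is allowed, and the bound (5) is $0$.
* At $m=1$, a suitable $\iota$ makes the bound at most $0.985Bv^2$.

By monotonicity, $\mathbb EW^*\le0$ for $m\le z+0.45v$. For $m=z+xv$ with $x\ge0.45$, interpolate linearly and use $(x-0.45)/0.55\le x^2/0.99$. In all cases,
$$\mathbb EW\le0.995B(m-z)^2-c\,\mathbb E\rho.\tag{6}$$

*Step 4: the remaining slack.* By (3), $(1-\rho)R\le D+1$. So (2) gives $W\le3\rho-G/2$ when $D\le2$. When $D>2$, use (4) at the two values of $m$ above and interpolate in the same way. This gives
$$\mathbb EW\le0.995B(m-z)^2+3\,\mathbb E\rho-\tfrac12\mathbb EG .$$
A convex combination with (6) has slack $\Omega(\mathbb E[\rho+G])$.

Finally, for $D\le2$ the hypothesis implies $1-D_t\le G+3q$. Since $\Pr[D\le2]\ge1/2$, we get $\mathbb E|D-1|\le4\,\mathbb E[G+3\rho]$. ∎

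We need a version that tolerates violations of the hypothesis. Define the *defect* and the *violations* of a profile by
$$\Delta_i=\rho_i+s_i+|D_i-1|+G_i,\qquad\Delta=\mathbb E\Delta_i,$$
$$e_{ti}=\mathbf 1[q_{ti}<1]\big(R_i(1-P'q_{ti})-D_i-D_t\big)_+ .$$
Also let $Y_i=D_i+(1-P's_i)R_i$.

**Lemma 3.2.** *There are absolute constants $\eta,c_1\in(0,0.01]$ such that every profile satisfies*
$$\mathbb E[(1-\rho_i)Y_i+\Lambda_i]\le3+0.995B(m-z)^2-c_1\Delta+O(\mathbb Ee_{ti}).$$

*Proof.* Raise $q$ to $q'=\min\{1,(1+\eta)q+e/(PR)\}$, reading $0/0$ as $0$. The new profile satisfies the hypothesis of Lemma 3.1.

By (2), this change lowers $W$ by at most $\mathbb E_t(q'-q)(R+D_t)$. If $q<1$, then $R\le3(D+D_t+e)$. If $e>0$, then $D_t<R$. So the mean decrease is at most
$$O(\eta)\,\mathbb E[q(D+D_t)]+O(\mathbb Ee)\le O(\eta)\,\mathbb E[\rho+|D-1|]+O(\mathbb Ee).$$
For small $\eta$, half of the slack in Lemma 3.1 survives.

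Using $P'$ in $Y_i$ gains a further $\eta P\,\mathbb E[s(1-\rho)R]$. This supplies the slack in $s$, because $s\le2s(1-\rho)R+\rho+|D-1|+2G$. ∎

## 4 Finding Good Lists via Geometry

### 4.1 Thin metrics

**Lemma 4.1.** *In a $c$-thin metric, the scores $\ell_i(h)=d(i,h)$ give $\sigma$-good lists for $\sigma=2-c_1c/100$.*

*Proof.* A normalizing $Q_i\in[r_i,3r_i]$ exists by continuity. Take $R_i=Q_i$, or $R_i=0$ if $r_i=0$. By (1) and the triangle inequality, $H_i\le Y_i$ and $e_{ti}=0$. By Lemma 3.2, it suffices to show $\Delta\ge c/100$.

Suppose not. Then the indices with $|D-1|\le c/8$ have probability at least $0.92$. Any two of them satisfy
$$d(i,t)\ge(D_i+1-G_i)(1-q_{ti})\ge2-c/8-G_i-3q_{ti}.$$
Their mean distance therefore exceeds $2-c/4$. Thinness bounds it by $(2-c)(1+c/8)\le2-3c/4$, a contradiction. ∎

### 4.2 A kernel on $\ell_p$

Let $\delta=p-1\in(0,1/4]$. For $s,t\ge0$ define the nonnegative functions
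$$\psi^+(s,t)=s^p+t^p-|s-t|^p,\qquad\psi^-(s,t)=(s+t)^p-s^p-t^p .$$
For vectors $u,u'$, let $K^+(u,u')$ be the sum of $\psi^+(|u_l|,|u'_l|)$ over the coordinates $l$ where their signs agree. Let $K^-(u,u')$ be the sum of $\psi^-(|u_l|,|u'_l|)$ over the coordinates where they disagree. Then
$$K(u,u'):=K^+(u,u')-K^-(u,u')=\|u\|^p+\|u'\|^p-\|u-u'\|^p .$$
Our kernel is
$$Z(u,u')=\sum_l\operatorname{sgn}(u_lu'_l)\,\psi^-(|u_l|,|u'_l|).$$
We extend all kernels bilinearly to finitely supported signed measures.

**Lemma 4.2.**

1. *$\|u-u'\|^p\le\|u\|^p+\|u'\|^p-Z(u,u')$.*
2. *$Z$ is positive semidefinite, and $|Z(u,u')|=O(\delta)(\|u\|^p+\|u'\|^p)$.*
3. *For every $\mu$, we have $|K^-(\mu,\mu)|\le2\delta K^+(\mu,\mu)$ and $Z(\mu,\mu)\le8\delta K(\mu,\mu)$.*

*Proof.* Part 1 amounts to $\psi^-\le\psi^+$. This follows from $(s+t)^p+|s-t|^p\le2(s^2+t^2)^{p/2}\le2(s^p+t^p)$.

Next, $\psi^\pm(s,t)=p\delta\int_0^s\!\int_0^t|x\mp x'|^{\delta-1}dx'\,dx$. Put $b=(1-\delta)/2$ and pass to logarithmic coordinates. The quadratic forms of $\psi^-$ and $\psi^+$ become convolution forms, evaluated at the same function. Their kernels are $(2\cosh(x/2))^{-2b}$ and $|2\sinh(x/2)|^{-2b}$. The Fourier transforms of these kernels are Beta integrals, equal respectively to
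$$\frac{|\Gamma(b+\mathrm i\xi)|^2}{\Gamma(2b)}\qquad\text{and}\qquad\frac{|\Gamma(b+\mathrm i\xi)|^2}{\Gamma(2b)}\cdot\frac{\cosh\pi\xi}{\cos\pi b}.$$
Since $\cos\pi b=\sin(\pi\delta/2)\le2\delta$, we get $0\preceq\psi^-\preceq2\delta\psi^+$.

It suffices to prove the remaining claims in one coordinate. Let $\mu_1$ and $\mu_2$ be the restrictions of $\mu$ to the positive axis and the reflected negative axis. Evaluated at $(\mu,\mu)$,
$$K^+=\psi^+(\mu_1,\mu_1)+\psi^+(\mu_2,\mu_2),\quad K^-=2\psi^-(\mu_1,\mu_2),\quad Z=\psi^-(\mu_1-\mu_2,\mu_1-\mu_2).$$
Thus $|K^-|\le2\delta K^+$ and $0\le Z\le4\delta K^+\le8\delta K$. The bound in Part 2 follows from Cauchy–Schwarz and $Z(u,u)=(2^p-2)\|u\|^p$. ∎

### 4.3 Tilted lists

Call a pair $(i,j)$ *critical* if $i\in S_j$, $V_j>0$, $d(i,j)\le2c_j$ and $c_j/10\le r_i\le10c_j$.

Let $\mu_i$ be the probability distribution on the vectors $j-i$, over critical pairs $(i,j)$, with weights proportional to $w_jV_j/c_j^p$. Put $\mu_i=0$ if there is no such pair. Define
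$$Z_i(u)=Z(\mu_i,u),\qquad M_i=Z(\mu_i,\mu_i)\ge0,\qquad\ell_i(h)=\|h-i\|^p-Z_i(h-i).$$
By Lemma 4.2,
$$|Z_i(u)|=O(\delta)(r_i^p+\|u\|^p).\tag{7}$$
For small $\delta$, continuity therefore gives a normalizing $Q_i\in[0.9r_i^p,3r_i^p]$. It solves a piecewise linear equation in $1/Q_i$.

The cancellation below is in the spirit of Markov type [Bal92]. Positive semidefiniteness also enters the Euclidean analyses of [ACC+26, BGH+26b].

**Theorem 4.3.** *If $\delta$ is below an absolute constant, these lists are $\sigma$-good for $\sigma=3^{1/p}-1$.*

*Proof.* For a critical pair, let
$$N_{ij}=\sum_hy_hq_{hi}\big[Z_i(h-i)-Z(j-i,h-i)\big]+M_i-Z_i(j-i).$$
Put $N_{ij}=0$ for all other pairs. The definition of $\mu_i$ gives $\sum_jw_jV_jN_{ij}/c_j^p=0$ for every $i$. Let $\lambda=3^{1/p-1}/p=1-O(\delta)$. It suffices to prove, for every client with $V_j>0$, that
$$\mathcal E_j\le1+\sigma+0.995B(m-z)^2+\lambda\,\mathbb E_iN_{ij}/c_j^p .\tag{8}$$
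Fix $j$ and scale so that $c_j=1$. All implied constants are absolute. We will choose numbers $R_i$ and apply Lemma 3.2.

*Noncritical pieces.* Put $R_i=(1+C\delta)Q_i^{1/p}$ for a large constant $C$, or $R_i=0$ if $r_i=0$. By (1), (7) and the triangle inequality,
$$H_i\le Y_i,\qquad\mathbb E_te_{ti}=O(\delta)(1+D_i).$$
Moreover $1+D_i=O(\Delta_i)$. This is clear if $D_i>2$. Otherwise there are two cases.

* If $r_i<1/10$, then $G_i\ge1/2$.
* If $r_i>10$, then $q_{ti}=1$ whenever $D_t\le2$, so $\rho_i\ge1/2$.

Since $2-\sigma=O(\delta)$, we conclude that
$$(1-\rho_i)H_i\le(1-\rho_i)Y_i-(2-\sigma)+O(\delta\Delta_i),\qquad\mathbb E_te_{ti}=O(\delta\Delta_i).\tag{9}$$

*Critical pieces: rerouting.* Put $R_i=Q_i+Z_i(j-i)$, which lies in $(0,50)$. If $q_{hi}>0$, then Lemma 4.2 and (1) give
$$d(h,j)^p\le D_i^p+Q_i(1-P'q_{hi})+Z_i(h-i)-Z(j-i,h-i).$$
Each $Z$-term here is $O(\delta)$. Apply $x^{1/p}\le3^{1/p}+\lambda(x-3)$, average over $h\notin S_j$, and multiply by $1-\rho_i$.

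Replacing the resulting $Z$-terms by their average over the whole list costs $O(\delta\rho_i)$. For bounded $D$ we have $|D^p-D|=O(\delta|D-1|)$. Also,
$$Q_i(1-P's_i)=R_i(1-P's_i)-Z_i(j-i)+O(\delta s_i),\qquad(3-Y_i)_+=O(\Delta_i).$$
Therefore
$$(1-\rho_i)H_i\le(1-\rho_i)Y_i-(2-\sigma)+\lambda(N_{ij}-M_i)+O(\delta\Delta_i).\tag{10}$$

*Critical pieces: violations.* Let
$$M=\mathbb E[M_i;\ i\text{ critical}],\qquad J^\pm=\mathbb E[K^\pm(i-j,t-j);\ D_i,D_t\le50].$$
Lemma 4.2 gives $J^-\le2\delta J^+$.

Fix a critical $i$. If $D_t>50$, then $e_{ti}=0$. For $D_t\le50$, put $f_{ti}=|Z_i(t-i)-Z_i(j-i)|$. If also $q_{ti}<1$, expand $\|t-i\|^p=D_i^p+D_t^p-K^++K^-$ in (1), with the kernels evaluated at $(i-j,t-j)$. This gives
$$R_i(1-P'q_{ti})-D_i-D_t+K^+\ \le\ K^-+f_{ti}+O(\delta)\big(|D_i-1|+|D_t-1|+q_{ti}\big).\tag{11}$$

Write $[u]$ for the point mass at $u$. For suitable signs $\xi_t$, we have $\mathbb E_t[f_{ti};D_t\le50]=Z(\mu_i,\mu)$, where
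$$\mu=\mathbb E_t\big[\xi_t([t-i]-[j-i]);\ D_t\le50\big].$$
Since $\mu$ has total mass zero, $K(\mu,\mu)$ is invariant under translation. Translating by $i-j$ shows that $K(\mu,\mu)\le J^++J^-$. By Cauchy–Schwarz and Lemma 4.2,
$$Z(\mu_i,\mu)\le\sqrt{8\delta M_i(J^++J^-)}=O(\sqrt\delta)(M_i+J^+).$$
So the right side of (11) has total expectation $O(\sqrt\delta)(\Delta+M+J^+)$.

We use this twice. First, since $D_i+1-R_i\le G_i$, inequality (11) bounds $K^+$ by its right side plus $O(G_i+|D_t-1|+q_{ti})$. Pairs with $q_{ti}=1$ or with $i$ noncritical contribute $O(\Delta)$ to $J^+$. Hence
$$J^+\le O(\Delta)+O(\sqrt\delta)(M+J^+),$$
and so $J^+=O(\Delta+M)$ for small $\delta$. Second, since $K^+\ge0$, inequalities (9) and (11) now give
$$\mathbb Ee_{ti}=O(\sqrt\delta)(\Delta+M).$$

Combining (9), (10) and Lemma 3.2, we obtain
$$\mathcal E_j\le1+\sigma+0.995B(m-z)^2+\lambda\,\mathbb E_iN_{ij}-c_1\Delta-\lambda M+O(\sqrt\delta)(\Delta+M).$$
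For small $\delta$, the last three terms have a nonpositive sum. This proves (8). ∎

## 5 Optimal Bifactor Approximation

This section and the next prove Theorems 1.1 and 1.3. They use only the existence of $\sigma$-good lists for all states and weights.

For UFL, solve the LP with objective $\gamma F^*+(1+\sigma e^{-\gamma}+\varepsilon)C^*$. Run the process with $g=\varepsilon$ and $w_j=n_h=1$. The expected mass removed in an iteration is $1$, so the process takes expected polynomial time.

In each iteration, piece $i$ is chosen with probability $y_i/y(U)$. This equals the expected mass that it loses. Hence the expected opening cost is at most $F^*$. Since $\Phi$ is a nonnegative supermartingale, the expected connection cost is at most $(1+\sigma/e+\varepsilon)C^*$.

Now apply the standard random augmentation: also open a Poisson sample of the original pieces, with intensity $(\gamma-1)y$. With probability $1-e^{1-\gamma}$, the sample meets the original set $S_j$, and its first point there is distributed according to $y$. The expected opening cost is now at most $\gamma F^*$. The expected connection cost is at most
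$$(1-e^{1-\gamma})C^*+e^{1-\gamma}(1+\sigma/e+\varepsilon)C^*\le(1+\sigma e^{-\gamma}+\varepsilon)C^*.\qquad∎$$

## 6 Optimal Approximation for $k$-Median

We use two known results.

* **Preparation** [OAI26, Section 3]. Let $\varepsilon>0$ and let $1/g$ be a sufficiently large even constant. In expected polynomial time, a fractional solution can be randomly converted to one whose openings are multiples of $g$. Its total mass is at least $1$ and increases by at most $3g$. The expected fractional cost of each client grows by a factor of at most $1+\varepsilon$.
* **Pseudo-approximation** [LS16]. An algorithm that opens $k+O(1)$ facilities at cost at most $\alpha\cdot\mathrm{OPT}_k$ yields an $(\alpha+\varepsilon)$-approximation for $k$-Median. The reduction makes polynomially many calls, on instances obtained by deleting facilities.

Prepare an optimal LP solution and split it into pieces of mass $g$. As in [BGH+26b], we split large removals and bias the process slightly. Put
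$$\xi=\varepsilon g,\qquad L=40/\xi,\qquad w_j=(1+\xi)^{|S_j|}\le e^\varepsilon,\qquad n_h=\max\Big\{1,\Big\lceil\tfrac1L\sum_iy_iq_{hi}\Big\rceil\Big\}.$$
Sample $T$ by dependent rounding [Sri01], so that $y(T)$ is within $g$ of its mean. Let $X=1-y(T)$. Execute the sampled iteration with probability $1$ if $X<0$, and with probability $1/(1+\xi)$ otherwise. Up to a common factor, this gives each outcome a weight $\omega\in\{1,1+\xi\}$. Each attempt removes mass at least $1/4$ in expectation.

*Cost.* Let primes denote values after the iteration. Every outcome satisfies
$$\omega(w_j'\phi_j'-w_j\phi_j)\le w_j(\phi_j'-\phi_j).$$
Indeed, if $S_j$ shrinks then $\omega w'_j\le w_j$, and otherwise $w'_j=w_j$ and $\phi_j'\le\phi_j$. So $\Phi$ remains a supermartingale, and the expected cost is at most $(1+\sigma/e+O(\varepsilon))\mathrm{OPT}_k$.

*Number of facilities.* Before biasing,
$$\mathbb EX=\frac{\sum_h(n_h-1)y_h}{\sum_hn_hy_h}.$$
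If $n_h>1$, then $X\le-L/4$. Hence the positive and negative parts of $X$ satisfy $\mathbb EX_+\le(1+4/L)\mathbb EX_-$. Since $-L\le X\le1$, taking $\zeta=\xi/(10L)$ gives
$$\mathbb E[\omega(e^{\zeta X}-1)]\le\zeta(1+\zeta)\mathbb EX_+-\zeta(1+\xi)(1-\zeta L)\mathbb EX_-\le0 .$$
Thus $\exp(\zeta(I+y(U)))$ is a supermartingale, where $I$ counts executed iterations. With probability at least $1-\varepsilon$, we open at most $k+2+\zeta^{-1}\ln(1/\varepsilon)$ facilities.

Repeat the process and keep the cheapest outcome within this budget. With high probability, this is the required pseudo-approximation. ∎

## 7 Hardness

We start from Feige's theorem in the following form [Fei98, FLT04]. For every $\varepsilon>0$, it is NP-hard to distinguish two cases for set systems whose set sizes and element frequencies are bounded by a constant.

* **Yes:** some $k$ sets cover all elements.
* **No:** for every $l$, any $l$ sets miss at least an $e^{-l/k}-\varepsilon$ fraction of the elements.

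Color the sets with a constant number $d\ge2$ of colors, so that intersecting sets get different colors. Let $\mathcal X$ consist of the sets and a symbol $\bot$, and put $n=|\mathcal X|$. For an element $j$, let $x_a(j)$ be the set of color $a$ containing $j$, or $\bot$ if there is none.

Choose uniformly random maps $\pi_a:[N]^{[d]\setminus\{a\}}\to\mathcal X$. We place the points in the Boolean cube, as in [CKL22].

* For each element $j$ and each $t\in[N]^d$ with $\pi_a(t_{-a})=x_a(j)$ for all $a$, create a client at $\sum_b\mathbf e_{b,t_b}$.
* For each $(a,t_{-a})$ with $\pi_a(t_{-a})\ne\bot$, create a facility at $\sum_{b\ne a}\mathbf e_{b,t_b}$.

A client is at distance $1$ from the facilities indexed by restrictions of its tuple. It is at distance at least $3^{1/p}=1+\sigma$ from all others.

Let $\nu_{a,x}=n\mathbf 1[\pi_a=x]$ and $\zeta=\varepsilon/(10dn^d)$. A *test* on $[N]^{[d]\setminus\{a\}}$ is a product $\prod_{b\ne a}\chi_b$, where $\chi_b$ takes values in $[0,1]$ and ignores $t_b$. The next lemma uses the minimax proof of the dense model theorem [Gow10, RTTV08].

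**Lemma 7.1.** *For some $N=\mathrm{poly}(n)$, the following holds with high probability for all $a$ and $x$. We have $|\mathbb E\nu_{a,x}-1|\le\zeta$. Every $f$ with $0\le f\le\nu_{a,x}$ has a model $\tilde f$ with values in $[0,1]$ such that $|\mathbb E(f-\tilde f)\chi|\le\zeta$ for all tests $\chi$.*

*Proof.* By multilinearity, it suffices to consider tests with Boolean factors. There are at most $2^{dN^{d-2}}$ of these.

Suppose $f$ has no model. By minimax, some convex combination $\varphi$ of signed tests has $\mathbb Ef\varphi-\mathbb E\varphi_+>\zeta$. Hence $\mathbb E(\nu_{a,x}-1)\varphi_+>\zeta$. By sampling, some average $\varphi'$ of $\lceil(4n/\zeta)^2\rceil$ signed tests has $\mathbb E|\varphi-\varphi'|\le\zeta/(4n)$. Then $\mathbb E(\nu_{a,x}-1)\varphi'_+>\zeta/2$.

For fixed $\varphi'$, Hoeffding's inequality bounds the probability of this event by $\exp(-\zeta^2N^{d-1}/(2n^2))$. There are only $\exp(\mathrm{poly}(n)N^{d-2})$ choices of $\varphi'$, so a union bound applies. The claim about the means also follows from Hoeffding's inequality. ∎

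*Proof of Theorem 1.2.* Let $k'=kN^{d-1}/n$, and let $m'$ be $(N/n)^d$ times the number of elements. Given an open set $S$, obtain $f_{a,x}$ from $\nu_{a,x}$ by setting it to zero at open facilities. The number of clients with no open facility at distance $1$ is
$$m'\,\mathbb E_{j,t}\prod_af_{a,x_a(j)}(t_{-a}).$$
Replace the factors by their models one at a time, conditioning on $t_a$ when replacing factor $a$. This changes the expectation by at most $dn^{d-1}\zeta$. Replacing each $\tilde f_{a,\bot}$ by $1$ changes it by at most a further $2d\zeta$. Taking $S=\emptyset$ shows that there are $(1\pm\varepsilon)m'$ clients.

The resulting expectation is the mean fraction of elements missed in the following experiment. Choose $t$ uniformly. Then take each set $x$, of color $a$, independently with probability $1-\tilde f_{a,x}(t_{-a})$. In expectation, this takes at most $k|S|/k'+2n\zeta$ sets.

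In the No case, Jensen's inequality therefore shows that the connection cost of $S$ is at least
$$m'\big(1+\sigma e^{-|S|/k'}-O(\varepsilon)\big).$$
In the Yes case, open $(a,t_{-a})$ whenever $\pi_a(t_{-a})$ is a set of color $a$ in the cover. This uses at most $(1+\varepsilon)k'$ facilities and has connection cost at most $(1+\varepsilon)m'$. The bound for $k$-Median follows.

For UFL, give every facility the cost $\sigma e^{-\gamma}m'/k'$. The function $x\mapsto x\sigma e^{-\gamma}+\sigma e^{-x}$ is minimized at $x=\gamma$. So in the No case every solution costs at least
$$m'(\gamma\sigma e^{-\gamma}+1+\sigma e^{-\gamma}-O(\varepsilon)).$$
In the Yes case, a $(\gamma,\lambda_c)$-approximation pays at most $m'(\gamma\sigma e^{-\gamma}+\lambda_c+O(\varepsilon))$. If $\lambda_c<1+\sigma e^{-\gamma}$, it distinguishes the two cases for small $\varepsilon$. ∎

## 8 Conclusion

The main remaining question is how far the exact formula extends, and what the thresholds are at $p=2$. Our proof needs $p$ near $1$ so that the slack of Lemma 3.2 exceeds the geometric errors. Reaching larger $p$ seems to require a comparison inequality designed for the norm itself.

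## References

[ACC+26] A. Anand, M. Charikar, V. Cohen-Addad, R. Gao, F. Grandoni, E. Lee, A. Sharma, E. van Wijland. Spectral dual fitting for $k$-means. arXiv:2607.14654.

[BA10] J. Byrka, K. Aardal. An optimal bifactor approximation algorithm for the metric uncapacitated facility location problem. *SIAM J. Comput.*, 2010.

[Bal92] K. Ball. Markov chains, Riesz transforms and Lipschitz maps. *GAFA*, 1992.

[BGH+26a] J. Byrka, Y. Guo, Y. Hu, S. Li, C. Wan, Z. Wang. $k$-Clustering via iterative randomized rounding. arXiv:2604.06046.

[BGH+26b] J. Byrka, Y. Guo, Y. S. Hu, S. Li, Y. Shin, P. Vajanopath, C. Wan, Z. Wang. Iterative randomized rounding for $k$-median in general and Euclidean metrics. arXiv:2610.31229.

[CKL22] V. Cohen-Addad, Karthik C. S., E. Lee. Johnson Coverage Hypothesis: Inapproximability of $k$-means and $k$-median in $\ell_p$-metrics. *SODA*, 2022.

[Fei98] U. Feige. A threshold of $\ln n$ for approximating set cover. *J. ACM*, 1998.

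[FLT04] U. Feige, L. Lovász, P. Tetali. Approximating min sum set cover. *Algorithmica*, 2004.

[GK99] S. Guha, S. Khuller. Greedy strikes back: Improved facility location algorithms. *J. Algorithms*, 1999.

[Gow10] W. T. Gowers. Decompositions, approximate structure, transference, and the Hahn–Banach theorem. *Bull. LMS*, 2010.

[HMM26] M. Hajiaghayi, M. Mahdian, V. Mirrokni. Metric facility location at the approximation threshold. arXiv:2611.35229.

[JMS02] K. Jain, M. Mahdian, A. Saberi. A new greedy approach for facility location problems. *STOC*, 2002.

[LS16] S. Li, O. Svensson. Approximating $k$-median via pseudo-approximation. *SIAM J. Comput.*, 2016.

[LS25] E. Lee, K. Shin. Facility location on high-dimensional Euclidean spaces. arXiv:2501.18105.

[OAI26] OpenAI. The approximation threshold for metric $k$-median. Preprint, github.com/openai/math, 2026.

[RTTV08] O. Reingold, L. Trevisan, M. Tulsiani, S. Vadhan. Dense subsets of pseudorandom sets. *FOCS*, 2008.

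[Sri01] A. Srinivasan. Distributions on level-sets with applications to approximation algorithms. *FOCS*, 2001.

## A Appendix: Postponed Estimates for Lemma 3.1

Let $B_0=2-4/e$ and $\alpha_1=a(z,1)-1$. We have $B=2\int_0^1te^{-t}e^{vt}dt$ and $d\alpha_1/dv=v\,dB/dv$. So both are power series in $v$ with nonnegative coefficients, and both equal $1$ at $v=1$. Hence
$$.321v+.113v^2\le B-B_0\le.3213v+.1504v^2,\qquad2/e\le\alpha_1\le2/e+.2643v^2 .$$
It follows that $\max(1/2,\ .576-.088v^2)\le\theta\le.577$. Since $\kappa$ is concave in $P$, we also have $\kappa\ge.9234-.2016(B-B_0)$.

**The case $m=1$.** Here $(1-\alpha)\theta=2\theta-1$ and $S=\kappa-\beta$. The bounds above give
$$\max(\alpha,\beta)-1+P\le.161v+.34v^2,\qquad2P(1-P)\ge.388+.1v,$$
$$\beta-(1-\alpha)\theta\le.377+.322v+.327v^2,\qquad-S\le-.394+.388v+.182v^2 .$$
The ratio $(.161+.34v)^2/(.388+.1v)$ is convex. Checking its endpoints shows that we may take $2\iota=(.067+.448v)v^2$.

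If $\chi\le\theta$, maximizing the quadratic in $\nu$ gives
$$F\le\frac{(.71v+.509v^2)^2}{4(.377+.322v+.327v^2)}\le.41v^2 .$$

If $\chi>\theta$, then $F=\nu(1-\nu)\theta-\nu S+(1-\nu)(\chi-\theta)$, and
$$\chi-\theta\le-.199+.322v+.365v^2-.336v^3 .$$
This cubic is negative on $[0,.47]$. On $[.47,1]$ it is concave and at most $.445v-.209$. Substituting this bound and maximizing over $\nu$ gives
$$F\le.445v-.209+\frac{(.31+.21v)^2}{2.308}\le.41v^2 .$$

In both cases, (5) is at most $(.477+.448v)v^2\le.985Bv^2$.

**The case $m=z+.45v=1-.55v$.** Compared with the previous case, $\alpha$ and $\beta$ each decrease by $.55Bv$. Therefore
$$\alpha-1+P\le v(-.129+.164v-.062v^2)\le0,$$
$$\beta+P\le(.53+.47v)(1.5-.55v)+2c<1 .$$
So $\iota=0$ is allowed. Also $S>0$, since $\kappa\ge1-P$. Using $\theta\ge1/2$, we get
$$\chi-(\kappa-\beta)\le-.017+.71v+.509v^2-1.375Bv\le-.017-.016v+.068v^2-.155v^3<0,$$
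$$\chi-(1-P-\beta/2)\le-.094+.644v+.478v^2-1.1Bv\le-.094+.064v+.125v^2-.124v^3<0 .$$
Thus $\chi_+<S$. Since $\chi\le\beta$ and $S\le1-\beta$, we also have $\chi<1/2\le\theta$. Hence $F\le0$ on $[0,1]$, as required. ∎
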